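# Alexandrov's theorem in complex hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed embedded hypersurface of constant mean curvature in $\mathbb{CH}^n$, $n\ge 25$, is a geodesic sphere. For every $n\ge2$, the same holds if the mean curvature is at least $160n$. No stability, symmetry, convexity or topological assumption is made. The proof uses a quasilinear Dirichlet problem and a divergence identity.

## 1. Introduction

Alexandrov [1] proved that a closed embedded hypersurface of constant mean curvature (CMC) in Euclidean space, real hyperbolic space or a hemisphere is a geodesic sphere. Reilly [11] and Montiel–Ros [10] gave integral proofs, and Brendle [2] extended the theorem to a large class of warped products.

Geodesic spheres have constant mean curvature in every rank one symmetric space, and it is a long-standing question whether Alexandrov's theorem holds in complex hyperbolic space. The methods above do not apply there. For $n\geq 2$, $\mathbb{CH}^n$ has no reflections in hypersurfaces and no umbilic hypersurfaces, and all its conformal vector fields are Killing.

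The best previous results that I know of require an additional hypothesis.

* X. Wang [12] proved that a closed embedded CMC hypersurface of $\mathbb{CH}^n$ is a geodesic sphere if it is *Hopf*, that is, if $J\nu$ is everywhere a principal direction.
* Kalaj [8], in his recent preprint on the Gromov–Ros isoperimetric conjecture, obtains the same conclusion if the hypersurface is *stable* under volume-preserving variations.

An extension of Alexandrov's theorem to $\mathbb{CH}^2$ was stated in [5]. That paper was followed by an erratum, and the general question is posed again in [12].

Normalize $\mathbb{CH}^n$ to have holomorphic sectional curvature $-4$. Let $H$ be the sum of the principal curvatures with respect to the outward normal. A sphere of radius $r$ has $H=(2n-1)\coth r+\tanh r$.

**Theorem 1.** *Let $\Sigma\subset\mathbb{CH}^n$ be a smooth, closed, connected, embedded hypersurface with constant mean curvature $H$. Suppose that either*

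*(I) $n\ge25$, or*

*(II) $n\ge2$ and $H\ge160n$.*

*Then $\Sigma$ is a geodesic sphere.*

Case (I) follows from a statement about arbitrary domains.

**Theorem 2.** *Let $n\ge25$, and let $\Omega\subset\mathbb{CH}^n$ be a smooth bounded connected domain which is not a geodesic ball. Then there is a smooth divergence-free vector field $\mathcal Y$ on $\overline\Omega$ with $\int_{\partial\Omega}H\,\mathcal Y\cdot\nu>0$.*

Comparison with an enclosing sphere shows that $H>2n$ for every closed CMC hypersurface. Theorem 1 therefore leaves open only the range $2\le n\le24$, $2n<H<160n$, which I do not settle. The constants are not optimized.

Case (II) assumes no bound on area or curvature, and its analogue fails in some homogeneous spaces. Open hemispheres of certain Berger spheres contain embedded CMC tori with arbitrarily large mean curvature [9].

**The idea.** Here is a Euclidean prototype. Fix a positive definite matrix $M$ and solve $\operatorname{tr}(M\nabla^2u)=\operatorname{tr}M$ in $\Omega$, with $u=0$ on $\partial\Omega$. The field $\mathcal Y=M(z-\nabla u)$ is divergence-free. With $E=\nabla^2u-I$ and $r=(|\nabla u|^2-2u)^{1/2}$, one finds
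$$\int_{\partial\Omega}H\,\mathcal Y\cdot\nu=\int_\Omega \frac1r\operatorname{tr}\Big(ME\Big(I-\frac{\nabla u\otimes\nabla u}{r^2}\Big)E\Big)\ge0 .$$
The point is that $M$ need not be a multiple of the identity, so no conformal field is needed.

In $\mathbb{CH}^n$ the corresponding identity contains terms linear in $E$, which have no sign. We cancel them exactly using the complex structure, and then bound the quadratic errors this creates.

Divergence identities of this general kind go back to Reilly [11] and, in the CR setting, to Jerison and Lee [7]. Excluding critical points by an explicit variation is in the spirit of continuous Steiner symmetrization [3, 4]. The proof below uses only standard elliptic theory.

## 2. Calculus relative to the model solutions

Write $X\cdot Z$ for the metric, and let $i$ act on vectors as $J$. The Hermitian product $\langle X,Z\rangle=X\cdot Z+i\,X\cdot JZ$ is complex linear in $X$. We write $(X\otimes Z)v=(Z\cdot v)X$.

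A *model* is a function $u_0=\log\cosh d(\cdot,z_0)+\text{const}$. The Hessian of the distance function has eigenvalues $0$, $2\coth 2d$ and $\coth d$. It follows that $\nabla^2u_0=S_{\nabla u_0}$, where
$$S_pX=X-\langle p,X\rangle p=X-(p\cdot X)p+(Jp\cdot X)Jp .$$
Every 1-jet $(z,u,p)$ with $|p|<1$ is the jet of exactly one model.

For a function $u$ with $|\nabla u|<1$, set
$$p=\nabla u,\qquad E=\nabla^2u-S_p,\qquad t=\operatorname{tr}E,$$
$$s=|p|^2,\qquad x=1-s,\qquad y=e^{2u},\qquad P=xy,\qquad \tau=\sqrt s,\qquad c=\sqrt x .$$
When $u\le0$ we also put $T=\sqrt{1-P}$. Then $T^2=1-y+ys\ge\max(s,1-y)$. For a model, $T$ is the hyperbolic tangent of the radius of the zero set.

Let $\nu=p/\tau$, or any unit vector if $p=0$. Let $\xi=J\nu$ and $\mathcal H=\{\nu,\xi\}^\perp$, and decompose vectors as $v=v_\nu\nu+v_\xi\xi+v_h$. Let $E_h$ be the $\mathcal H\times\mathcal H$ block of $E$, and put
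$$t_h=\operatorname{tr}E_h,\qquad U=(E\xi)_h,\qquad W=(E\nu)_h .$$

For a tensor $\Phi(z,u,p)$, let $D\Phi$ be its covariant derivative along the model with the given jet. Let $\delta_v\Phi$ be its derivative in $p$ in the direction $v$, with $z,u$ fixed. Along any function $u$, the chain rule gives
$$\nabla_X\Phi=D_X\Phi+\delta_{EX}\Phi. \tag{1}$$
For example, $D_Xp=S_pX$, $D_Xx=-2x\,p\cdot X$, $D_Xy=2y\,p\cdot X$ and $DP=0$.

Fix a point $o$, and let $h=\cosh d(o,\cdot)$ and $w=\nabla h$, so that $h^2-|w|^2=1$. Define
$$\eta=h-\langle p,w\rangle,\qquad f=\frac{|\eta|^2}{x},\qquad Y=\frac{x}{\bar\eta}\,w-p,\qquad A+iB=\langle Y,p\rangle .$$
Note that $|\eta|\ge h-|w|>0$ for $|p|\le1$. We use the linear forms
$$q(v)=\frac{v_\nu}{c},\qquad k(v)=\frac{v\cdot Y}{c},\qquad \ell(v)=\frac{v\cdot J(Y+p)}{c}.$$

**Lemma 3.** *We have*
$$Df=0,\qquad D_XY=\langle Y,p\rangle X-\langle p,X\rangle Y, \tag{2}$$
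$$\delta\log f=-2k/c,\qquad \delta_vY=-v+c^{-1}(k-\tau q-i\ell)(v)\,(Y+p), \tag{3}$$
$$Y_\nu^2+Y_\xi^2+|Y_h|^2/x\le1. \tag{4}$$

*Proof.* We have $\nabla_Xw=hX+\theta(X)Jw$, where $\theta(X)=X\cdot Jw/h$. Hence $D_X\eta=-(\langle p,X\rangle+i\theta(X))\eta$, which gives $Df=0$ and
$$D_X(w/\bar\eta)=(h/\bar\eta)X+\langle X,p\rangle w/\bar\eta .$$
Since $h/\bar\eta=1+\langle w/\bar\eta,p\rangle$, this proves (2).

Formula (3) follows from $\delta_v\eta=-\langle v,w\rangle$ and $\delta_vx=-2p\cdot v$.

Finally, $\langle\nu,Y\rangle=(\langle\nu,w\rangle-\tau h)/\eta$ and
$$|\eta|^2-|\langle\nu,w\rangle-\tau h|^2=x(1+|w_h|^2).$$
So the left side of (4) equals $1-1/f$. ∎

Set $\gamma=17/2$ and $\mathcal Y=y^{-n}f^\gamma Y$. Define the quadratic form $a(v)=-f^{-\gamma}\,v\cdot\delta_v(f^\gamma Y)$, and denote its symmetric endomorphism by $a$ as well. By (3),
$$a(v)=|v_h|^2+v_\xi^2+q(v)^2+\ell(v)^2+16k(v)^2. \tag{5}$$
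By (2), $\operatorname{tr}DY=2nA$, so $\operatorname{tr}D\mathcal Y=0$. Therefore
$$\operatorname{div}\mathcal Y=-y^{-n}f^\gamma\operatorname{tr}(aE). \tag{6}$$

## 3. A Dirichlet problem

Let $\Omega$ be a smooth bounded connected domain and $H_0$ a constant. Put
$$G^0=I-\frac{y}{T^2}\,p\otimes p,\qquad \Lambda=\frac{2n-1+T^2-H_0T}{y}.$$
We treat two cases together.

* **Case I.** Here $n\ge25$, $H_0$ is arbitrary, and $\chi\equiv0$.
* **Case II.** Here $n\geq2$ and $H_0\ge160n$. We fix a smooth function $\chi=\chi(T)\in[0,1]$ with $\chi=0$ for $T\le1/20$, $\chi=1$ for $T\ge1/10$, and $|\chi'|\le21$.

**Proposition 4.** *There is $u\in C^\infty(\overline\Omega)$ with $\max|\nabla u|<1$ such that*
$$\operatorname{tr}(aE)+\chi\,\big(\operatorname{tr}(G^0E)+\Lambda\big)=0 \ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{7}$$
*It satisfies $u<0$ in $\Omega$ and $\nabla u\ne0$ on $\partial\Omega$. In particular, $T>0$ on $\overline\Omega$.*

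*Proof.* We first extend the equation to $u>0$. Regard $\chi$ as a function of $T^2=1-xy$, equal to zero when $1-xy\le1/400$. Multiply it by a cutoff in $u$ that equals $1$ for $y\le1$ and $0$ for $y\ge1+1/800$. Then $G^0\ge-\frac12I$ on the support of $\chi$, so
$$\mathbf a:=a+\chi G^0\ge\tfrac12a\ge\tfrac12(I+x^{-1}p\otimes p).$$
Equation (7) is the case $\lambda=1$ of
$$\operatorname{tr}(\mathbf a\nabla^2u)=\lambda g,\qquad g=\operatorname{tr}(\mathbf aS_p)-\chi\Lambda,\qquad u|_{\partial\Omega}=0. \tag{8}$$
Write $\mathbf a=17x^{-1}p\otimes p+\mathbf b$. Since $Y+p=xw/\bar\eta$ and $S_pp=xp$, both $\mathbf b$ and $g$ are smooth in $(z,u,p)$ up to $|p|=1$. Also $g>0$ wherever $\chi=0$ and $|p|<1$.

Let $u$ be a smooth solution of (8) with $\max|\nabla u|<1$ and $\lambda\in[0,1]$. Then $|u|\le\operatorname{diam}\Omega$. If $\lambda=0$, then $u=0$. Suppose $\lambda>0$. At a nonnegative interior maximum we would have $\chi=0$ and $g>0$, which is impossible. So $u<0$ in $\Omega$. If $\nabla u$ vanished at a boundary point, then $\chi$ would vanish nearby, contradicting Hopf's lemma.

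*Gradient bound.* Let $\varphi=-\log x$, so that $\nabla^2u\,p=\frac x2\nabla\varphi$. Consider a maximum point of $\varphi-Ku$, where $K\ge2$, and suppose that $x\le K^{-2}$ there. The constants $C$ below are independent of $u$, $\lambda$ and $K$.

Suppose the point is on $\partial\Omega$. Then the mixed normal-tangential entries of $\nabla^2u$ vanish, and $u_{\nu\nu}\ge xK/2$. The tangential entries are bounded by the second fundamental form of $\partial\Omega$. As $\mathbf a(\nu)\ge1/(2x)$, equation (8) gives $K\le C$.

Suppose the point is interior. Write (8) as
$$\gamma\,p\cdot\nabla\varphi+\operatorname{tr}(\mathbf b\nabla^2u)=\lambda g. \tag{9}$$
The Ricci identity gives
$$\tfrac x2\nabla^2\varphi=\nabla_p\nabla^2u+(\nabla^2u)^2+\tfrac x2\nabla\varphi\otimes\nabla\varphi+O(1).$$
Moreover, $\operatorname{tr}(\mathbf b(\nabla^2u)^2)\ge\frac12|\nabla^2u|^2-\frac{17}4x|\nabla\varphi|^2$. Differentiating (9) in the direction $p$ therefore yields
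$$\tfrac x2\operatorname{tr}(\mathbf a\nabla^2\varphi)\ge\tfrac12|\nabla^2u|^2-Cx|\nabla\varphi|^2-C(1+x|\nabla\varphi|)(1+|\nabla^2u|).$$
At the maximum, $\nabla\varphi=Kp$, and the left side is at most $\frac x2K\lambda g\le C$. Thus $|\nabla^2u|\le C$ there. Now (9) gives $Ks\le C$, where $s\ge3/4$.

Both alternatives are impossible for a sufficiently large fixed $K$. Hence $\varphi\le2\log K+K\operatorname{diam}\Omega$. That is, $|\nabla u|\le1-d_0$ for some $d_0>0$ independent of $u$ and $\lambda$.

*Existence.* The equation is now uniformly elliptic, and [6, Theorem 13.7] gives a uniform bound $\|u\|_{C^{1,\alpha}(\overline\Omega)}\le C_1$ for some $\alpha\in(0,1)$. Let
$$\mathcal O=\{v\in C^{1,\alpha}(\overline\Omega):\ \max|\nabla v|<1-d_0/2,\ \|v\|_{C^{1,\alpha}}<C_1+1\}.$$
For $v\in\overline{\mathcal O}$, let $\mathcal Tv$ solve the linear Dirichlet problem obtained by freezing $\mathbf a$ and $g$ at $v$, with $\lambda=1$. By Schauder theory, $\mathcal T$ is continuous and compact, and solutions of $u=\lambda\mathcal Tu$ are smooth. None of them lies on $\partial\mathcal O$. The Leray–Schauder degree therefore gives a solution for $\lambda=1$. ∎

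## 4. Six linear identities

In this section $u$ is any smooth function with $|\nabla u|<1$. The symbol $\equiv$ means equality modulo terms homogeneous quadratic in $E$. Those terms are computed exactly in Section 5.

Apply the Ricci identity and (1) to $\nabla p=S_p+E$. The terms without $E$ cancel, because they cancel for models. This leaves the exact Codazzi equation
$$(\nabla_XE)Z-(\nabla_ZE)X=\langle EX,Z\rangle p+\langle p,Z\rangle EX-\langle EZ,X\rangle p-\langle p,X\rangle EZ. \tag{10}$$
Antilinear maps have real trace zero, so tracing in $X$ gives
$$(\operatorname{div}E-dt)(Z)=E(p,Z)+E(Jp,JZ)+t\,p\cdot Z. \tag{11}$$

For a vector $Z=Z(z,u,p)$, put
$$\beta_Z=E(\cdot,Z),\qquad \mathcal N_ZX=\langle Z,p\rangle X-\langle p,X\rangle Z-D_XZ .$$
Pairing (10) with $Z$ gives
$$(d\beta_Z+2\,du\wedge\beta_Z)(X,X')\equiv EX\cdot\mathcal N_ZX'-EX'\cdot\mathcal N_ZX. \tag{12}$$
For any complex function $\phi(z,u,p)$ we have
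$$\mathcal N_Y=0,\qquad \mathcal N_{JZ}=J\mathcal N_Z,\qquad \mathcal N_{\phi p}X=-x\phi X-(D_X\phi)p. \tag{13}$$

Let $\Pi=sJ-Jp\otimes p+p\otimes Jp$. This skew endomorphism equals $sJ$ on $\mathcal H$ and annihilates $\nu$ and $\xi$. Abbreviate
$$L_1=E(p,Y),\qquad L_2=E(Jp,JY),$$
$$N_0=A\,E(p,p),\qquad N_1=B\,E(p,Jp),\qquad N_2=A\,E(Jp,Jp).$$
For a function $\mu(x,y)$, put $\dot\mu=y\mu_y-x\mu_x$, so that $D_X\mu=2\dot\mu\,p\cdot X$. In the variables $(x,P)$, the dot is $-x\partial_x$.

**Lemma 5.** *For each field $F_j$ below, $y^{n-1}\operatorname{div}(y^{1-n}\mu F_j)$ is congruent to the expression on its right.*

| Field | Linear part |
|---|---|
| $F_1=tY-EY$ | $2\dot\mu\,tA+2((n-1)\mu-\dot\mu)L_1-2\mu L_2$ |
| $F_2=E(p,p)Y-E(p,Y)p$ | $2(\dot\mu-\mu)(N_0-sL_1)-(2n-1)x\mu L_1$ |
| $F_3=E(Jp,Jp)Y-E(Jp,Y)Jp$ | $2(\dot\mu-\mu)N_2+x\mu(L_1+2L_2)$ |
| $F_4=\Pi EJY$ | $2(n-1)\mu L_2$ |
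| $F_5=\Pi EJ(Ap)$ | $\mu[-xs\,tA+xN_0-N_1+(2n-s)N_2-sL_2]$ |
| $F_6=\Pi EJ(BJp)$ | $\mu[sL_1-N_0-(2n-1)N_1]$ |

*Proof.* We first compute $\operatorname{div}F_j$. By (2), $\operatorname{tr}(E\,DY)=tA-L_1+L_2$. Together with (11), this gives
$$\operatorname{div}F_1\equiv2(n-1)tA-2L_2 .$$

For $F_2$ and $F_3$ we use the general formula
$$\operatorname{div}\big(\beta(Z)Y-\beta(Y)Z\big)=d\beta(Y,Z)+\beta\big(Z\operatorname{div}Y-Y\operatorname{div}Z+[Y,Z]\big).$$
On a model, $\operatorname{div}Y=2nA$, $\operatorname{div}p=2n$, $\operatorname{div}Jp=0$, and
$$[Y,p]=(1+s)Y-2Ap,\qquad [Y,Jp]=xJY-2AJp .$$
By (12) and (13),
$$d\beta_p(Y,p)\equiv-2N_0+2sL_1,\qquad d\beta_{Jp}(Y,Jp)\equiv-2N_2+x(L_1+L_2).$$
Hence
$$\operatorname{div}F_2\equiv(2n-4)N_0-(2n-1-3s)L_1,\qquad \operatorname{div}F_3\equiv(2n-4)N_2+x(L_1+2L_2).$$

For an orthonormal basis $e_j$,
$$\sum_j(D_{e_j}\Pi)e_j=(2x-2n-x+1+s)Jp=-2(n-1)Jp .$$
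Thus (12) gives
$$\operatorname{div}(\Pi EJZ)\equiv2(n-1)E(Jp,JZ)-\sum_jEe_j\cdot J\mathcal N_Z\Pi e_j .$$
For $Z=Y$ the sum vanishes, which handles $F_4$. By (2), the gradients of $A$ and $B$ on a model are $Y-Ap-BJp$ and $-J(Y-Ap-BJp)$. Using (13) with $\phi=A$ and $\phi=iB$, we obtain
$$\operatorname{div}F_5\equiv2(n-1)N_2-xs\,t_hA-E(\Pi Y,Jp),$$
$$\operatorname{div}F_6\equiv-2(n-1)N_1-E(\Pi JY,p).$$
In these formulas,
$$st_hA=stA-N_0-N_2,\qquad E(\Pi Y,Jp)=sL_2-N_2+N_1,$$
$$E(\Pi JY,p)=-sL_1+N_0+N_1 .$$

Finally, differentiating the weight contributes $2(\dot\mu-(n-1)\mu)\,p\cdot F_j$. The six values of $p\cdot F_j$ are $tA-L_1$, $N_0-sL_1$, $N_2$, $0$, $0$, $0$. ∎

## 5. The divergence formula

From now on $u$ is the solution from Proposition 4. We define a symmetric endomorphism $G$ and a vector $Z$.

**In Case I**, put $\varepsilon=1/(2n-1)\le1/49$ and $\sigma=(x+P)/2$, and set
$$G=mI+m_1\,p\otimes p+m_2\,Jp\otimes Jp,\qquad Z=2\varepsilon(Y-Ap)+\kappa xY+2\varepsilon^2BJp,$$
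where
$$m=1+\varepsilon(x-P)(1-\sigma),\qquad m_1=-\frac y{T^2}-\varepsilon(1-y)(\sigma+\varepsilon),$$
$$m_2=-(1-y)(1+\varepsilon\sigma),\qquad \kappa=\frac{\varepsilon+(1+\varepsilon)(1-y)}{n-1}.$$
Since $P\le\sigma\le x$, the eigenvalues of $G$ on $\mathcal H$, $\xi$ and $\nu$ satisfy
$$\begin{aligned}
G_h&=m\ge1,\\
G_\xi&=1-s(1-y)+\varepsilon(1-y)(x-\sigma)\ge x,\\
G_\nu&=(1-y)\big(T^{-2}+\varepsilon(x-\sigma-\varepsilon s)\big)\ge(1-\varepsilon^2)(1-y).
\end{aligned} \tag{14}$$

**In Case II**, set $G=G^0$ and $Z=\frac{1-\chi}{n-1}Y$. Then $G_h=G_\xi=1$ and $G_\nu=(1-y)/T^2\le1$.

In both cases $G>0$ in $\Omega$, and $G=I-\nu\otimes\nu$ on $\partial\Omega$. Define the smooth vector field
$$V=\frac{y^{1-n}f^\gamma}{T}\Big[(\operatorname{tr}(GE)+\Lambda)Y-GEY+\Pi EJZ\Big].$$
On $\partial\Omega$, the vector $\nu$ is the outward normal, $T=\tau$, and $\operatorname{tr}(GE)=\tau H-(2n-1+s)$. Therefore
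$$V\cdot\nu=(H-H_0)\,\mathcal Y\cdot\nu\qquad\text{on }\partial\Omega. \tag{15}$$

Let $e_j$ be an orthonormal basis consisting of $\nu$, $\xi$ and a basis of $\mathcal H$, and let $G_j$ be the corresponding eigenvalues of $G$. Define
$$Q=\sum_jG_j\,a(Ee_j),$$
$$R_1=T\sum_je_j\cdot\Big[\operatorname{tr}\big(\delta_{Ee_j}(G/T)\,E\big)Y-\delta_{Ee_j}(G/T)\,EY\Big],$$
$$R_2=Tf^{-\gamma}\sum_je_j\cdot\delta_{Ee_j}\big(T^{-1}f^\gamma\,\Pi EJZ\big).$$
Here $E$ is held fixed under $\delta$.

**Proposition 6.** *In $\Omega$,*
$$\operatorname{div}V=\frac{y^{1-n}f^\gamma}{T}\Big[Q+R_1+R_2+\chi\big((\operatorname{tr}(GE)+\Lambda)^2-2L_2\big)\Big]. \tag{16}$$

*Proof.* Write $V=V_0+V_1$, where $V_0=\big(\frac{2n-1}T+T-H_0\big)\mathcal Y$ and $V_1$ is linear in $E$. We omit the common factor $y^{1-n}f^\gamma/T$ from all divergences. Since $\nabla T=yEp/T$, formula (6) shows that $V_0$ contributes
$$\Big(1-\frac{2n-1}{T^2}\Big)L_1-\Lambda\operatorname{tr}(aE). \tag{17}$$

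By (1), $\operatorname{div}V_1$ consists of terms containing $\nabla E$, terms coming from $D$, and terms coming from $\delta$. As in Section 4, equation (10) converts the first group into terms exactly linear in $E$. The second group is also linear. So the quadratic part consists precisely of the $\delta$-terms. Differentiating the factor $f^\gamma Y$ in the first two terms of $V_1$ gives $Q-\operatorname{tr}(aE)\operatorname{tr}(GE)$. The remaining $\delta$-terms are $R_1+R_2$.

Because $D(f^\gamma/T)=0$, the linear part is given by Lemma 5. In Case I the weights of $F_1,\dots,F_6$ are
$$m,\quad m_1,\quad m_2,\quad m_0:=2\varepsilon+\kappa x,\quad -2\varepsilon,\quad 2\varepsilon^2 .$$
They satisfy
$$\dot m=-\varepsilon xs,\qquad \dot m_1-m_1=\varepsilon(x+\varepsilon),\qquad \dot m_2-m_2=1+\varepsilon x,$$
$$(n-1)m_0=m-xm_2-\varepsilon s .$$
These four relations say that the coefficients of $tA$, $N_0$, $N_2$ and $L_2$ vanish. The coefficient of $N_1$ is $2\varepsilon-2\varepsilon^2(2n-1)=0$. The coefficient of $L_1$ reduces to
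$$2(n-1)m-(2n-1)xm_1+xm_2=2(n-1)+\frac{(2n-1)P}{T^2}=\frac{2n-1}{T^2}-1,$$
which cancels the first term of (17).

In Case II the weights are $1$, $-y/T^2$, $0$, $\frac{1-\chi}{n-1}$, $0$, $0$. The coefficient of $L_1$ is the same as before, that of $L_2$ is $-2\chi$, and the others vanish.

Finally, (7) gives $-\operatorname{tr}(aE)(\operatorname{tr}(GE)+\Lambda)=\chi(\operatorname{tr}(GE)+\Lambda)^2$ in both cases. ∎

## 6. Positivity

All estimates in this section are pointwise in $\Omega$.

### The term $R_1$

**Lemma 7.** *In Case I, $|R_1|\le\frac7{16}Q$. In Case II, $R_1=0$.*

*Proof.* Differentiating $G/T$ gives $R_1=EY\cdot(r_1+r_2)$, where
$$r_1=\alpha_1(tp-Ep),\qquad r_2=-3m_2JEJp+\alpha_2\big(E(Jp,Jp)p-E(p,Jp)Jp\big),$$
$$\alpha_1=2\partial_sm-\frac{ym}{T^2}-m_1,\qquad \alpha_2=2\partial_sm_2-\frac{ym_2}{T^2}.$$
Here $\partial_s$ is taken at fixed $y$. In Case II we have $m=1$, $m_1=-y/T^2$ and $m_2=0$, so $r_1=r_2=0$.

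In Case I,
$$\alpha_1=\varepsilon(1-y)\Big(5\sigma-2+\varepsilon-\frac{P(1-\sigma)}{T^2}\Big),\qquad \alpha_2=\varepsilon(1-y^2)+\frac{y|m_2|}{T^2}.$$
Since $0\le P(1-\sigma)/T^2\le\sigma$ and $ys\le T^2$, we get
$$|\alpha_1|\le(3+\varepsilon)\varepsilon(1-y),\qquad 0\le s\alpha_2\le3|m_2|\le3(1+\varepsilon)(1-y).$$
In components,
$$r_1=\tau\alpha_1\big[(t_h+E_{\xi\xi})\nu-E_{\nu\xi}\xi-W\big],$$
$$r_2=\tau\big[3|m_2|JU-(3|m_2|-s\alpha_2)(E_{\xi\xi}\nu-E_{\nu\xi}\xi)\big].$$

Write $Q=Q'+16Q''$, where $Q''=\sum_jG_jk(Ee_j)^2=x^{-1}EY\cdot GEY$. By (5) and (14),
$$Q'\ge|E_h|^2+|U|^2+|W|^2+xE_{\xi\xi}^2+E_{\nu\xi}^2 .$$
For any vector $r$, (14) also gives
$$|r|_*^2:=x\,r\cdot G^{-1}r\le|r_h|^2+r_\xi^2+\frac{x\,r_\nu^2}{(1-\varepsilon^2)(1-y)} .$$
Using $(t_h+E_{\xi\xi})^2\le\varepsilon^{-1}(|E_h|^2+E_{\xi\xi}^2)$, we obtain
$$|r_1+r_2|_*\le\frac{(3+\varepsilon)\sqrt\varepsilon+3(1+\varepsilon)}{\sqrt{1-\varepsilon^2}}\sqrt{Q'}\le\tfrac72\sqrt{Q'} .$$
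Thus $|R_1|\le\frac72\sqrt{Q'Q''}\le\frac7{16}Q$. ∎

### The term $R_2$

Fix $z$ and $u$, and regard $b(v)=v\cdot JZ$ as a 1-form in the variable $p$. Its exterior derivative is $db(v,v')=\delta_vb(v')-\delta_{v'}b(v)$. Let $\|\cdot\|$ be the operator norm of 1-forms and 2-forms with respect to the inner product $a$. Note that $\|\alpha\wedge\beta\|\le\|\alpha\|\,\|\beta\|$.

**Lemma 8.** *In both cases,*
$$|R_2|\le\Big[\frac s2\|db\|+\frac{\tau\|b\|}{c}\Big(\frac{\sqrt{2n-2}}2+3.54\Big)\Big]Q .$$

*Proof.* Let $Q_h=\sum_{e_j\in\mathcal H}a(Ee_j)$ and $Q_\xi=x\,a(E\xi)$. Then $Q_h+Q_\xi\le Q$.

Put $\psi=\log(f^\gamma/T)$. The terms of $R_2$ in which $\Pi$ is not differentiated sum to
$$-\frac s2\sum_{e_j\in\mathcal H}(db+\delta\psi\wedge b)(Ee_j,EJe_j).$$
Here we used that $\Pi$ is skew, and antisymmetrized by replacing $e_j$ with $Je_j$. Since $\delta\psi=-17k/c-y\tau c\,q/T^2$, we have
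$$\frac s2\|\delta\psi\|\le\frac\tau c\Big(\frac{17}8\tau+\frac x2\Big)\le\frac{17\tau}{8c}.$$
So these terms are bounded by $\big(\frac s2\|db\|+\frac{17\tau}{8c}\|b\|\big)Q$.

The terms in which $\Pi$ is differentiated sum to
$$EJZ\cdot(tJp-EJp-JEp)=\tau\,EJZ\cdot(t_h\xi-U-JW).$$
We have
$$|EJZ\cdot\xi|\le c^{-1}\|b\|\sqrt{Q_\xi},\qquad |(EJZ)_h|\le\|b\|\sqrt{Q_h},$$
$$|t_h|\le\sqrt{(2n-2)Q_h},\qquad |U+JW|\le\sqrt{2Q_h}.$$
So these terms are bounded by $\frac\tau c\|b\|\big(\frac12\sqrt{2n-2}+\sqrt2\big)Q$. Finally, $\frac{17}8+\sqrt2<3.54$. ∎

The next lemma provides bounds that remain uniform as $|p|\to1$. Define
$$b_0(v)=v\cdot JY,\qquad b_1(v)=v\cdot J(Y-Ap),\qquad b_2=xb_0,\qquad b_3(v)=-B\,v\cdot p .$$

**Lemma 9.** *We have*
$$\|b_0\|\le1,\qquad \|b_1\|\le c,\qquad \|b_2\|\le c^2,\qquad \|b_3\|\le c,$$
$$\|db_0\|\le2,\qquad \|db_1\|\le5.5,\qquad s\|db_2\|\le1.15,\qquad \|db_3\|\le4 .$$

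*Proof.* The first line follows from (4) and (5), since
$$b_1(v)=xY_\nu v_\xi-cY_\xi\,q(v)+v_h\cdot JY_h .$$

Let $\omega(v,v')=Jv\cdot v'$, and let $\omega_h$ be its $\mathcal H$-part. By (3),
$$db_0=-2\omega-2\tau\,q\wedge\ell=-2\big(\omega_h+q\wedge(c\,\xi^\flat+\tau\ell)\big).$$
As $c^2+\tau^2=1$, formula (5) and Cauchy–Schwarz give $\|db_0\|\le2$. Hence
$$s\|db_2\|\le2sx+2\tau^3c\le\tfrac12+\tfrac{3\sqrt3}8<1.15 .$$

Put $\zeta=\langle\nu,Y+p\rangle/c$, so that $|A+s+iB|=\tau c|\zeta|\le2$. By (3),
$$\delta A=c(k-\tau q)+c^{-1}\big[(A+s)(k-\tau q)+B\ell\big],$$
$$\delta B=-c\ell+c^{-1}\big[B(k-\tau q)-(A+s)\ell\big].$$
Thus $\|\delta A\|\le\sqrt{17/16}\,(c+\tau|\zeta|)$ and $c\|\delta B\|\le4$. The second inequality bounds $db_3=-\tau c\,\delta B\wedge q$.

Expanding $\langle v,Y+p\rangle$ gives
$$i\zeta v_\xi=k(v)+i\ell(v)-c^{-1}\langle v_h,Y_h\rangle-\langle\nu,Y\rangle q(v).$$
By (4), this implies $|\zeta|^2v_\xi^2\le2(a(v)-v_\xi^2)$. In other words, $\|\xi^\flat\|\le(1+|\zeta|^2/2)^{-1/2}$. Since $c+\tau|\zeta|\le\sqrt2\,(1+|\zeta|^2/2)^{1/2}$, we conclude that
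$$\|\delta A\wedge\xi^\flat\|\le\sqrt{17/8}<1.5 .$$
Therefore $db_1=db_0-2A\omega-\tau\,\delta A\wedge\xi^\flat$ has norm at most $5.5$. ∎

### The resulting inequality

**Proposition 10.** *In both cases,*
$$\operatorname{div}V\ge\frac{y^{1-n}f^\gamma}{50\,T}\,Q\qquad\text{in }\Omega .$$

*Proof in Case I.* Here $b=2\varepsilon b_1+\kappa b_2+2\varepsilon^2b_3$, and
$$0\le\kappa\le\frac{2\varepsilon(1+2\varepsilon)}{1-\varepsilon}\le\frac{17}8\varepsilon .$$
Lemma 9 and the inequality $\tau(1+c)\le3\sqrt3/4$ give
$$\frac{\tau\|b\|}c\le\frac{17}8\varepsilon\,\tau(1+c)\le2.77\,\varepsilon,$$
$$s\|db\|\le\Big(11+\frac{17}8\cdot1.15+8\varepsilon\Big)\varepsilon\le13.7\,\varepsilon .$$
By Lemma 8 and $\varepsilon\le1/49$,
$$|R_2|\le(16.7\,\varepsilon+1.385\sqrt\varepsilon)\,Q\le0.54\,Q .$$
Since $0.54+\frac7{16}<0.98$, the claim follows from (16) and Lemma 7.

*Proof in Case II.* Here $b=(1-\chi)b_0/(n-1)$ is supported where $\tau\le T\le1/10$. Since $\|\delta T\|\le y\tau c/T\le1$, we have $\|b\|\le1/(n-1)$ and $\|db\|\le23$. Lemma 8 gives
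$$|R_2|\le(0.115+0.101\cdot4.25)\,Q\le0.55\,Q .$$
We also have $|L_2|\le\sqrt Q$ and $|\operatorname{tr}(GE)|\le\sqrt{2nQ}$. On the support of $\chi$ we have $T\ge1/20$, and hence
$$-\Lambda\ge H_0/20-2n\ge6n\ge5\sqrt{2n}+2 .$$
We claim that, on this support,
$$(\operatorname{tr}(GE)+\Lambda)^2-2L_2\ge-0.4\,Q .$$
If $\sqrt Q\ge5$, this holds because $2\sqrt Q\le0.4\,Q$. If $\sqrt Q<5$, the square is at least $4$, while $2\sqrt Q\le0.4\,Q+2.5$. Since $R_1=0$, the bracket in (16) is at least $0.05\,Q$. ∎

## 7. Proofs of the theorems

The divergence theorem, (15) and Proposition 10 give
$$\int_{\partial\Omega}(H-H_0)\,\mathcal Y\cdot\nu\ \ge\ \frac1{50}\int_\Omega\frac{y^{1-n}f^\gamma}{T}\,Q. \tag{18}$$

We claim that the right side vanishes only if $\Omega$ is a geodesic ball. Both $G$ and $a$ are positive definite in $\Omega$, so its vanishing forces $E\equiv0$. Let $z_0\in\Omega$ be a minimum point of $u$, and let $z(r)$ be a unit-speed geodesic from $z_0$. As long as the geodesic stays in $\Omega$,
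$$\nabla_{\dot z}p=S_p\dot z,\qquad p(z_0)=0 .$$
The unique solution is $p=\tanh(r)\,\dot z$, so $u(z(r))=u(z_0)+\log\cosh r$. Recall that $u<0$ in $\Omega$ and $u=0$ on $\partial\Omega$. Hence every such geodesic first meets $\partial\Omega$ at the same distance $R$, given by $\cosh R=e^{-u(z_0)}$. Since $\Omega$ is connected, $\Omega=B_R(z_0)$.

*Proof of Theorem 2.* Use Case I with $H_0=0$. By (6) and (7), $\mathcal Y$ is divergence-free. Since $\Omega$ is not a ball, the right side of (18) is positive. ∎

*Proof of Theorem 1.* Since $\mathbb{CH}^n$ is diffeomorphic to $\mathbb R^{2n}$, the hypersurface $\Sigma$ bounds a bounded connected domain $\Omega$. Apply (18) with $H_0=H$, in Case I or Case II as appropriate. The left side vanishes, so $\Omega$ is a geodesic ball. ∎
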